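\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hI}{\hat{\mathcal{I}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hb}{\hat\beta}
\newcommand{\bb}{\bar\beta}
\newcommand{\Op}{O_{\prec}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\logit}{logit}

\title{Restoring Classical Likelihood Theory\\ in High-dimensional Logistic Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

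\begin{document}
\maketitle

\begin{abstract}
When the number $p$ of variables in a logistic model is a fixed fraction of the sample size $n$, the maximum-likelihood estimate is biased, its reported standard errors are too small, and the likelihood-ratio statistic is not chi-square. Sur and Cand\`es showed that for Gaussian covariates three scalar corrections repair these defects. For other covariate distributions the bias need not be parallel to the true coefficient vector, and then no rescaling can remove it.

We introduce an explicit convex adjustment of the logistic negative log-likelihood. It has no tuning parameter and uses no knowledge of the covariate distribution or of the signal strength. We prove that it obeys the classical theory over an explicit range in which $p$ is proportional to $n$: (1) every linear contrast of its minimizer is asymptotically normal and centered at the truth, (2) the inverse Hessian gives the correct standard errors, which are of order $n^{-1/2}$, and (3) twice the log-likelihood ratio is asymptotically chi-square, with no rescaling. The coefficients need be neither sparse nor spread out, and the linear predictor need not be close to Gaussian. The covariates may be discrete, drawn from a mixture, or dependent within blocks of size $n^{1-c}$. Apart from moment and non-separation conditions, their distribution enters only through an index of skewness, which is needed only for exact centering.
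\end{abstract}

\section{Introduction}

\subsection{Logistic regression: classical and modern theory}

We observe independent pairs $(x_k,y_k)\in\R^p\times\{0,1\}$, $1\le k\le n$, with
\[
\PP(y_k=1\mid x_k)=\rho'(x_k^\top\beta),\qquad \rho(t)=\log(1+e^t).
\]
For fixed $p$, inference on $\beta$ rests on three facts. The maximum-likelihood estimate (MLE) is approximately normal and centered at $\beta$. The inverse Hessian of the negative log-likelihood estimates its covariance. The likelihood-ratio test (LRT) can be calibrated by a chi-square distribution. These facts are useful because they ask almost nothing of the covariates. One may put age, a treatment indicator, genotypes and an intercept in the same regression without modeling their joint law.

Sur and Cand\`es \cite{SC} showed that all three facts fail when $p/n\to\kappa>0$, and found their replacements for Gaussian covariates. The MLE is centered at $\alpha_\star\beta$, its fluctuations have an inflated scale $\sigma_\star$, and the LRT converges to a multiple of a chi-square. The constants solve a system of three equations that involves $\kappa$ and the signal strength.

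\subsection{Failures beyond Gaussian covariates}

The modern theory gives up the indifference of the classical one to the covariates. In the proportional regime the center $\mu$ of the MLE is described by an equation of the form
\[
\E\big[x\,f(x^\top\mu+\sigma Z,\,y)\big]=0,
\]
where $f$ is a nonlinear residual and the independent Gaussian variable $Z$ represents estimation noise. For Gaussian $x$, integration by parts forces $\mu$ to be a multiple of $\beta$. For a general $x$ the solution depends on the whole distribution of $x$. This breakdown is studied, for regularized fits, in \cite{ML,YLTL,ZLTL}. An influential binary covariate or a population made of two groups already takes us outside the Gaussian description. Standard errors are of order $n^{-1/2}$, so a very small discrepancy is enough to invalidate a p-value.

We therefore ask whether valid confidence intervals and tests exist when $p$ is proportional to $n$, the coefficients are unstructured, and the covariate distribution is unknown and far from Gaussian.

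\subsection{Our contribution}

We answer this question positively by changing the likelihood. The adjusted negative log-likelihood $\ell_\star$ of Section~\ref{sec:def} is convex and is computed from the data alone. We prove that
\begin{enumerate}
\item its minimizer is asymptotically normal and centered at $\beta$, in every direction;
\item its inverse Hessian gives the variance, in every direction;
\item its likelihood-ratio statistic satisfies Wilks' theorem.
\end{enumerate}
The directions covered include the intercept, coefficients of order one, and the coefficient of a treatment that depends nonlinearly on the other covariates. The procedure involves no sample splitting and no estimate of the signal strength.

The results have two limits. First, we cover the range in which the classical variance of a fitted log-odds is at most $3/4$. This is a part of the region where the MLE exists. Second, exact centering in \emph{every} direction is proved under a weak condition on the skewness of the covariates. Without it, all three statements hold around a deterministic point whose distance to $\beta$ is at most $n^{o(1)}$ standard errors of a single coordinate.

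\subsection{Prior work}

The Gaussian theory \cite{SCC,SC,CS} has been extended to arbitrary covariance matrices \cite{ZSC} and to penalized fits with an intercept \cite{Ster}. Its constants can be estimated from the data \cite{SLOE,Bellec}. Universality theorems \cite{MS,MHA} transfer risk formulas to covariates whose relevant projections are nearly Gaussian. Chen, Liu and Mukherjee \cite{CLM} construct root-$n$ moment estimators in the proportional regime. Their non-Gaussian results concern linear images of independent coordinates with delocalized coefficients. The works \cite{ML,YLTL,ZLTL} go beyond universality. They describe regularized estimators through equations that involve the unknown distribution of the data, and their aim is prediction error.

Methods that leave the covariate distribution unspecified have required $p=o(n)$. The MLE in exponential families needs $p^2=o(n)$ in general \cite{Portnoy}, and the jackknife reaches $p^{3/2}=o(n)$ up to logarithms \cite{Lin}. For smooth functionals of a mean, including least-squares coefficients, Chang and Kuchibhotla \cite{CK} reach $p\log^2n=o(n)$. Nonasymptotic bounds for the logistic likelihood ratio are given in \cite{CPZ}. In the proportional regime, results for general designs are known for the linear model \cite{CJN,LBE}. Firth's penalty \cite{Firth} removes the leading bias for fixed $p$, and its good behavior in high dimensions has been observed numerically \cite{KZ}. We know of no earlier method that gives exact root-$n$ inference on an arbitrary logistic coefficient in the setting of this paper.

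We use several ideas from elsewhere. The identity \eqref{eq:key} behind the adjustment is the conditional score of Stefanski and Carroll \cite{StC} for measurement-error models. The form of $\ell_\star$ is that of an adaptive Thouless--Anderson--Palmer free energy \cite{OW}, applied to counting the binary vectors with a given sufficient statistic; compare \cite{BH}. The use of a matrix square root to obtain concavity is familiar from Gaussian variational inference \cite{CB}. The proofs draw on leave-one-out analysis \cite{EK,SC}, covariance identities from Stein's method \cite{Chatterjee}, and the bookkeeping of fluctuation averaging for random matrices \cite{EKY}.

\section{Main Results}

\paragraph{Setting.} The observations are i.i.d.\ copies of a pair $(x,y)$ from the logistic model. The dimension, the vector $\beta$ and the law of $x$ may all depend on $n$. We do not center $x$, so it may contain an intercept. Put
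\[
\Sigma=\E[xx^\top],\qquad \cI_n=n\,\E[\rho''(x^\top\beta)\,xx^\top],
\]
so that $\cI_n$ is the Fisher information. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. We assume the following, with constants that do not depend on $n$.
\begin{description}
\item[(A1) Moments.] $\Sigma$ is invertible and $\beta^\top\Sigma\beta\le\gamma^2$. For each $q$ there is $K_q$ such that $\|v^\top x\|_{L^q}\le K_q\|v^\top x\|_{L^2}$ for all $v$.
\item[(A2) Dimensionality.] W.o.p., $x^\top\cI_n^{-1}x\le3/4$.
\item[(A3) Overlap.] There is $c_\circ>0$ such that, w.o.p., for every $v$ with $v^\top\Sigma v=1$ at least $c_\circ n$ observations satisfy $(2y_k-1)x_k^\top v\le-c_\circ$.
\end{description}
The quantity in (A2) is typically of order $p/n$. Condition (A3) says that the ordinary MLE exists with room to spare. Section~\ref{sec:examples} verifies both conditions for $p$ proportional to $n$.

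\subsection{The adjusted likelihood}\label{sec:def}

For $0\le z\le1/4$ and $0\le g\le1$ define
\begin{equation}\label{eq:R}
\phi(z)=\int_0^z\frac{2\,dr}{1+\sqrt{1-4r}},\qquad
R(\eta,g)=\max_{0\le m\le1}\Big\{\eta m-m\log m-(1-m)\log(1-m)-\tfrac12\phi\big(gm(1-m)\big)\Big\}.
\end{equation}
The \emph{adjusted negative log-likelihood} is
\begin{equation}\label{eq:ellstar}
\ell_\star(b)=\sup_C\Big\{\sum_{k=1}^n\big[R(x_k^\top b,\,x_k^\top Cx_k)-y_kx_k^\top b\big]+\tfrac12\log\det C\Big\},
\end{equation}
where $C$ ranges over the positive definite matrices with $x_k^\top Cx_k\le1$ for all $k$. The expression in braces is convex in $b$ and concave in $C^{1/2}$ (Lemma~\ref{lem:R}). Hence $\ell_\star$ is convex, and minimizing it is a convex--concave saddle point problem. For small $g$ we have $R(\eta,g)=\rho(\eta)-\frac g2\rho''(\eta)+O(g^2)$. Keeping these two terms and dropping the constraint on $C$ gives Firth's penalized likelihood.

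\begin{theorem}\label{thm:exist}
Assume {\rm(A1)--(A3)}. W.o.p., $\ell_\star$ has a unique minimizer $\hb$ and is smooth near it, and the Hessian $\hI=\nabla^2\ell_\star(\hb)$ satisfies $\hI\succeq c\,\cI_n$ for a constant $c>0$.
\end{theorem}

\subsection{A system of nonlinear equations}

W.o.p.\ the supremum in \eqref{eq:ellstar} at $\hb$ is attained in the interior, and the optimality conditions read
\begin{equation}\label{eq:system}
\left\{\begin{aligned}
0&=\sum_kx_k(y_k-m_k), & m_k&=\rho'\big(x_k^\top\hb+t_k(m_k-\tfrac12)\big),\\
t_k&=x_k^\top\Big(\sum_{l\ne k}w_lx_lx_l^\top\Big)^{-1}x_k,\qquad & w_k&=\frac{m_k(1-m_k)}{1-t_km_k(1-m_k)}.
\end{aligned}\right.
\end{equation}
With $t_k=0$ the first line is the usual likelihood equation. The number $t_k$ turns out to be the variance of the leave-one-out prediction of the $k$th log-odds. Every quantity in \eqref{eq:system} is a function of the data.

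\subsection{The distribution of the estimate}

Define the \emph{skewness index}
\[
\varsigma_n=\sup_P\big\|P(\cI_n^{-1/2}x)\big\|_{L^2},
\]
where $P$ ranges over the homogeneous cubic polynomials on $\R^p$ that are bounded by one on the unit ball. Under our assumptions $\varsigma_n\le1$ for large $n$. We call the covariates \emph{weakly skewed} if $\varsigma_n=O(n^{-c})$ for some $c>0$, that is, if this trivial bound can be improved by any power of $n$. The condition places no restriction on the skewness of individual coordinates. For instance, independent coordinates give $\varsigma_n=O(n^{-1/2})$.

\begin{theorem}\label{thm:normal}
Assume {\rm(A1)--(A3)}. There are deterministic vectors $\bb$ with the following properties.
\begin{enumerate}
\item[\rm(a)] For every $\varepsilon>0$ and all large $n$,
\begin{equation}\label{eq:bias}
\big\|\cI_n^{1/2}(\bb-\beta)\big\|\le n^{\varepsilon}\big(\varsigma_n+n^{-1/4}\big).
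\end{equation}
\item[\rm(b)] For every deterministic sequence of nonzero vectors $v\in\R^p$,
\begin{equation}\label{eq:wald}
\frac{v^\top(\hb-\bb)}{(v^\top\hI^{-1}v)^{1/2}}\ \stackrel{\rm d}{\longrightarrow}\ \mathcal N(0,1).
\end{equation}
If the covariates are weakly skewed, \eqref{eq:wald} holds with $\beta$ in place of $\bb$.
\item[\rm(c)] If $p/n$ is bounded away from zero, then $p^{-1}\tr(\cI_n\hI^{-1})\le e^{1/4}+o_P(1)$.
\end{enumerate}
\end{theorem}

For weakly skewed covariates, the interval $\hb_j\pm z_{1-\alpha/2}(\hI^{-1})_{jj}^{1/2}$ therefore has asymptotic coverage $1-\alpha$ for every $j$. Part (c) says that, in root mean square over directions, the standard errors exceed the Cram\'er--Rao bound by a factor of at most $e^{1/8}<1.14$.

The left side of \eqref{eq:bias} is the length of the entire bias vector, in units of standard errors. For the MLE with Gaussian covariates and nonzero signal strength, it is of order $\sqrt n$ \cite{SC,ZSC}. Here it is $n^{o(1)}$ with no condition on skewness. In particular, let $\lambda_n$ be the largest eigenvalue of $\Sigma^{-1}$ after rescaling to unit diagonal. Then $\sum_jn(\bb_j-\beta_j)^2/(\Sigma^{-1})_{jj}\le\lambda_nn^{o(1)}$. Under (A1)--(A3) alone, the intervals are thus asymptotically exact for all but $\lambda_nn^\varepsilon$ of the coordinates.

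\subsection{The distribution of the LRT}

For a $p\times r$ matrix $V$ of rank $r$ and $b_0\in\R^p$, put
\[
\mathrm{LR}(V,b_0)=\inf_{b:\,V^\top b=V^\top b_0}\ell_\star(b)-\inf_b\ell_\star(b).
\]

\begin{theorem}\label{thm:lrt}
Assume {\rm(A1)--(A3)} and fix $r$. For every deterministic sequence $V$ we have $2\,\mathrm{LR}(V,\bb)\stackrel{\rm d}{\to}\chi^2_r$. If the covariates are weakly skewed, then
\[
2\,\mathrm{LR}(V,\beta)\ \stackrel{\rm d}{\longrightarrow}\ \chi^2_r .
\]
\end{theorem}

To test whether $r$ coefficients vanish, one minimizes the same function $\ell_\star$ with and without the constraint and refers twice the difference to a chi-square table. All $p$ columns remain in \eqref{eq:ellstar} for both minimizations.

\subsection{Which covariates are covered?}\label{sec:examples}

\begin{proposition}\label{prop:examples}
Assume {\rm(A1)}.
\begin{enumerate}
\item[\rm(a)] There is $\kappa_0>0$, depending only on $K_4$ and $\gamma$, such that {\rm(A2)} and {\rm(A3)} hold if $x^\top\Sigma^{-1}x\le\kappa_0n$ w.o.p.
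\item[\rm(b)] Let $x\sim\mathcal N(0,\Sigma)$, $\beta^\top\Sigma\beta=\gamma^2$ and $\nu=\E\rho''(x^\top\beta)$. Then {\rm(A2)} and {\rm(A3)} hold if $p/n\to\kappa<3\nu/4$.
\item[\rm(c)] Let $1\le B\le n$ and suppose that $\Sigma^{-1/2}x=a+AW$, where $a$ is any random vector with $\E\|a\|^6=O(B^3)$. Suppose that, given some latent variable, $A$ is a fixed matrix of norm $O(1)$ and $W$ is a vector of dimension $O(n)$ made of independent centered blocks of size at most $B$, whose unit projections have sixth moments $O(1)$. Then $\varsigma_n=O(\sqrt{B/n})$.
\end{enumerate}
\end{proposition}

In (b) the range is $\kappa<3/16$ for $\gamma=0$. For $\gamma^2=5$ we have $\nu^{-1/2}\approx2.66$ \cite{SC}, so it includes the experiments of \cite{SC} at $\kappa=0.1$, though not those at $\kappa=0.2$.

Part (c) with $B=n^{1-c}$ covers linear transformations of independent variables, discrete or not. It covers genotypes with arbitrary dependence inside long blocks, bounded scale mixtures, and finite mixtures of such laws with weights bounded below. Since $a$ may depend on $W$, we may also append $n^{1-c}$ further covariates that depend on all the others in any way compatible with (A1).

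\section{Main Mathematical Ideas}

This section explains the argument informally. The appendices contain the complete proofs.

\subsection{A residual that is unbiased for every covariate vector}

Fix a log-odds $\eta$. Let $y\sim\mathrm{Bernoulli}(\rho'(\eta))$ and $h\sim\mathcal N(\eta,t)$ be independent. By Bayes' formula, the odds of $y=1$ given $h+t(y-\frac12)=z$ are
\[
e^\eta\exp\Big(\frac{(z+t/2-\eta)^2-(z-t/2-\eta)^2}{2t}\Big)=e^z .
\]
The unknown $\eta$ has disappeared, and we get the identity of \cite{StC},
\begin{equation}\label{eq:key}
\E\big[y\mid h+t(y-\tfrac12)\big]=\rho'\big(h+t(y-\tfrac12)\big).
\end{equation}
Now let $h_k=x_k^\top\hb-t_k(y_k-m_k)$, which approximates the prediction at $x_k$ made without the $k$th observation. By \eqref{eq:system}, $m_k=\rho'(h_k+t_k(y_k-\frac12))$. If $h_k$ is $\mathcal N(x_k^\top\beta,t_k)$ given $x_k$, then the residual $y_k-m_k$ has mean zero given $x_k$, whatever the law of $x_k$. The Gaussian noise here comes from averaging over the other observations, so the covariates need not be Gaussian.

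\subsection{The bias}

This shows only that unbiasedness is self-consistent. To prove it, we derive equations for the bias of $\hb$ and for the gap between its true covariance and the covariance assumed by the $t_k$. An energy identity shows that the linearized equations are stable (Lemma~\ref{lem:linear}). We then start from a sample of size $n^2$, where both errors are small, and remove observations one at a time.

A Gaussian approximation with the natural error $n^{-1/2}$ is not enough, since that is the size of a standard error. We need an Edgeworth expansion for contrasts of $\hb$, which are not asymptotically linear in this regime. It comes from a bound on repeated leave-one-out differences: each difference gains a factor $n^{-1/2}$, and averaging over the removed observation gains another (Proposition~\ref{prop:regular}). All terms of order $n^{-1/2}$ in the expansion are controlled by cubic forms in the new covariate vector. This is where $\varsigma_n$ enters.

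\subsection{The variance and the LRT}

To identify the variance of a given contrast, we multiply the estimating equations by that contrast and expand again. By \eqref{eq:key} the resulting terms combine into the same linear system as for the bias, with the error of the inverse Hessian as the unknown. So this error is small in operator norm. Wilks' theorem then follows by convex duality.

\section{Broader Implications and Future Directions}

In the range (A2), the failures found in \cite{SC} can be avoided by using a different objective function. The usual intervals and tests then apply, without a model for the covariates.

Several questions remain. We do not know the largest range in which such a theory is possible; the constant $3/4$ comes from our proof of global concavity. We do not know whether a further correction can remove the condition on skewness. Our results average over the covariates, and a version conditional on the design would be valuable. Finally, the theory is asymptotic, and we have not studied its accuracy in finite samples.

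\appendix

\section{The saddle point}\label{app:saddle}

\subsection{Conventions}

Constants $K,c>0$ may change from line to line. We use the Efron--Stein, bounded differences, symmetrization and contraction inequalities in their standard forms \cite{BLM}.

Conditioning the law of $x$ on the event in (A2) changes the law of the sample by $O(n^{-D})$ in total variation, for every $D$. By (A1) and the Cauchy--Schwarz inequality it changes $\Sigma$ and $\cI_n$ by factors $1+o(1)$. The problem is also invariant under linear changes of variables. So in Appendices~\ref{app:saddle}--\ref{app:end} we assume
\[
\Sigma=I,\qquad x^\top\cI_n^{-1}x\le0.755\quad\text{almost surely}.
\]
By the Paley--Zygmund and Markov inequalities,
\begin{equation}\label{eq:PZ}
\PP\big(|v^\top x|\ge\tfrac12,\ |x^\top\beta|\le K\big)\ge c\qquad\text{for all unit vectors }v.
\end{equation}
Hence $cI\preceq\cI_n/n\preceq I/4$. We write $u=x/\sqrt n$ and $u_k=x_k/\sqrt n$. Then $\|u\|\le1$ and $p\le n$.

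We write $A\prec a$, or $A=\Op(a)$, if $(\E\|A\|^q)^{1/q}\le K_{q,\varepsilon}n^\varepsilon a$ for all $q$ and $\varepsilon>0$, uniformly in all indices and deterministic parameters. For matrices $\|\cdot\|$ is the operator norm, and $\|\cdot\|_F$ and $\|\cdot\|_*$ are the Frobenius and nuclear norms. The relation $\prec$ is preserved by products, conditional expectations and maxima over polynomially many indices. The letter $\Lambda$ denotes a random variable with $\Lambda\prec1$.

If a vector $v$ and a matrix $N$ are independent of $x$, then (A1) and the singular value decomposition give
\begin{equation}\label{eq:marg}
v\prec a\ \Rightarrow\ x^\top v\prec a,\qquad\quad \|N\|_*/n\prec a\ \Rightarrow\ u^\top Nu\prec a.
\end{equation}
Similarly $\|u^\top Nu\|_{L^2}\le K\|N\|_*/n$ for deterministic $N$, and $\|\E[fx]\|\le\|f\|_{L^2}$ for scalar $f$.

The matrix Chernoff bound \cite{Tropp} gives $\PP(\|\sum_{k\le2n}u_ku_k^\top\|\ge r)\le p(2e/r)^r$, so this norm is $\Op(1)$. By Schur's inequality the Gram matrix $((u_k^\top u_l)^2)$ also has norm $\Op(1)$. With $|z|_n=(n^{-1}\sum_kz_k^2)^{1/2}$, it follows that for all $z,v,N$,
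\begin{equation}\label{eq:frame}
\begin{gathered}
\Big\|\frac1n\sum z_kx_k\Big\|+\frac1{\sqrt n}\Big\|\sum z_ku_ku_k^\top\Big\|_F\le\Lambda|z|_n,\qquad
\Big\|\sum z_ku_ku_k^\top\Big\|\le\Lambda\max|z_k|,\\
|(x_k^\top v)_k|_n\le\Lambda\|v\|,\qquad |(\|Nu_k\|)_k|_n\le\Lambda n^{-1/2}\|N\|_F .
\end{gathered}
\end{equation}

\subsection{The function $R$}

\begin{lemma}\label{lem:R}
Let $0\le g<1$. The maximizer $m$ in \eqref{eq:R} is unique. Put $d=m(1-m)$, $s=1-2m$, $t=g\phi'(gd)$ and $w=d\phi'(gd)$. Then
\begin{equation}\label{eq:local}
\partial_\eta R=m,\qquad \partial_gR=-\frac w2,\qquad w=\frac d{1-td},\qquad g=\frac t{1+wt},\qquad \logit m=\eta+t(m-\tfrac12).
\end{equation}
The function $R$ is convex in $\eta$, and $r\mapsto-R(\eta,r^2)$ is convex and increasing on $[0,1]$. For each $g_2<1$, on $\R\times[0,g_2]$ all derivatives of $R$ of positive order are bounded, and $\min(\partial_\eta^2R,w)\ge ce^{-|\eta|}$.
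\end{lemma}

\begin{proof}
Put $\lambda=td=gw$. Since $z\phi'(z)=(1-\sqrt{1-4z})/2$, we have $\lambda<1/2$ and $\phi'(gd)=1/(1-\lambda)$. The second derivative in $m$ of the function in \eqref{eq:R} is $-1/d+t-\frac12g^2s^2\phi''(gd)\le-1/(2d)$. This gives uniqueness, and \eqref{eq:local} follows from stationarity and the envelope theorem.

As a function of $(\logit m,g)$, $\eta$ has bounded derivatives, its derivative in $\logit m$ is at least $1/2$, and $|\eta-\logit m|\le1$. The last assertion follows. Convexity in $\eta$ holds because $R$ is a maximum of affine functions.

It remains to show that $\sqrt g\,w=\lambda/\sqrt g$ increases with $g$. At fixed $\eta$, let a dot denote the derivative in $\log g$, and put $\alpha=ts^2/(2-2\lambda)$. From \eqref{eq:local}, $\dot m=-ws\dot t/2$, so $\dot\lambda/\lambda=(1-\alpha)\dot t/t$. Differentiating $g=t(1-\lambda)$ gives $1=\dot t/t-\dot\lambda/(1-\lambda)$. Since $t\le1/(1-\lambda)\le1+2\lambda$, we have $ts^2=t-4\lambda\le1-2\lambda$ and $0\le\alpha\le1/2$. Therefore
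\[
\frac{\dot\lambda}{\lambda}=\Big(\frac1{1-\alpha}-\frac\lambda{1-\lambda}\Big)^{-1}\ge\frac12.\qedhere
\]
\end{proof}

For the proofs we modify $R$ where $g>0.99$, so that the constraint on $C$ can be dropped. We show later that w.o.p.\ the modification has no effect. Fix $0.99<g_1<g_2<1$. Let $\chi:[0,\infty)\to[0,g_2]$ be smooth and nondecreasing, equal to the identity on $[0,g_1]$ and constant on $[g_2,\infty)$. Let $\Omega$ be smooth and convex, zero on $[0,0.99]$, with $\Omega'$ equal to a large constant on $[g_1,\infty)$. Put
\[
\tilde R(\eta,g)=R(\eta,\chi(g))-\Omega(g).
\]
If the constant is large enough, $-\sqrt g\,\partial_g\tilde R$ is increasing on $[g_1,g_2]$, and elsewhere this is clear. Thus $\tilde R$ has the convexity properties and bounds of Lemma~\ref{lem:R} on all of $\R\times[0,\infty)$, with $-2\partial_g\tilde R$ in place of $w$.

\subsection{Existence and stability}

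We consider samples of size $n+O(1)$, always normalized by $n$. We allow weights $\omega_k\in[0,1]$, all but boundedly many equal to one. For $a\in\R^p$, a bounded matrix $B\succeq0$, and symmetric $L\succ0$, put $C=L^2$, $\eta_k=x_k^\top b$, $g_k=u_k^\top Cu_k$, and
\[
\cL(b,L)=\sum_k\omega_k\big[\tilde R(\eta_k,g_k)-y_k\eta_k\big]-na^\top b+\log\det L-\tfrac12\tr(BC).
\]
This is convex in $b$ and concave in $L$. With the bounded quantities $\psi_k=\omega_k(y_k-\partial_\eta\tilde R)$ and $w_k=-2\omega_k\partial_g\tilde R$, evaluated at $(\eta_k,g_k)$, the stationarity conditions are
\begin{equation}\label{eq:stat}
a+\frac1n\sum_k\psi_kx_k=0,\qquad C^{-1}=B+Q,\qquad Q=\sum_kw_ku_ku_k^\top .
\end{equation}

Call the sample \emph{good} if for every unit $v$ at least $c_\circ n/2$ observations of weight one satisfy $(2y_k-1)x_k^\top v\le-c_\circ$, and at most $c_\circ n/8$ satisfy $|x_k^\top v|>K_\circ$. For a large constant $K_\circ$ the sample is good w.o.p. Indeed, $\sup_vn^{-1}\sum\min(1,|x_k^\top v|/K_\circ)$ has mean $O(1/K_\circ)$ by symmetrization and contraction, and it has bounded differences $1/n$.

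\begin{lemma}\label{lem:saddle}
For a good sample and $\|a\|\le c$, the function $\cL$ has a unique saddle point, which depends smoothly on the parameters. It satisfies $\|b\|\le K$ and $Q-w_ku_ku_k^\top\succeq cI$ for all $k$. If $\tilde b$ and $\tilde C\succ0$ have bounded norms, and $\tilde\psi_k,\tilde w_k$ are computed from them, then
\begin{equation}\label{eq:stab}
\|b-\tilde b\|+\frac{\|C-\tilde C\|_F}{\sqrt n}\le K\Big\|a+\frac1n\sum\tilde\psi_kx_k\Big\|+\frac K{\sqrt n}\Big\|\tilde C^{-1}-B-\sum\tilde w_ku_ku_k^\top\Big\|_F .
\end{equation}
The same bound holds for the linearization of \eqref{eq:stat} at the saddle point.
\end{lemma}

\begin{proof}
We have $R=\rho+O(1)$ and $\rho(\eta)-y\eta\ge\max(0,-(2y-1)\eta)$. Hence $\cL(b,L)-\cL(0,L)\ge cn\|b\|-Kn$, and every minimizer in $b$ has norm at most $K$. For $b$ in a bounded set, all but $c_\circ n/8$ of the $|\eta_k|$ are bounded. For these indices $\partial_\eta^2\tilde R$ and $-\partial_g\tilde R$ are at least $c$, whatever $g_k$ is. Those of weight one satisfy $\sum u_ku_k^\top\succeq cI$, even after one is removed. So the maximizer in $L$ exists, satisfies \eqref{eq:stat}, and lies in a compact set with $\|L\|\le K$. The minimax theorem on compact convex sets now gives a saddle point.

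On bounded sets, $\nabla_b^2\cL\succeq cnI$ by the same count, and $-\nabla_L^2\cL\succeq cI$ because of the log-determinant. Strong monotonicity of $(\nabla_b\cL,-\nabla_L\cL)$ gives uniqueness and
\[
\sqrt n\|b-\tilde b\|+\|L-\tilde L\|_F\le K\big(n^{-1/2}\|\nabla_b\cL\|+\|\nabla_L\cL\|_F\big),
\]
with the gradients taken at $(\tilde b,\tilde L)$. Since $\nabla_L\cL$ is the symmetric part of $(C^{-1}-B-Q)L$, this is \eqref{eq:stab}. Letting $(\tilde b,\tilde C)$ tend to $(b,C)$ gives the linearized bound, and the implicit function theorem gives smoothness.
\end{proof}

From now on $b,C,\psi_k,\dots$ refer to the saddle point. Unless stated otherwise, $B=0$ and $a$ is deterministic with $\|a\|\le n^{-1/4}$. For a good sample these quantities and their derivatives are bounded by powers of $n$. For other samples we set them to zero. Identities that hold w.o.p.\ then hold up to errors $\Op(n^{-D})$, which we omit.

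We write $\nabla$ for the gradient in $a$ and $\partial_v=v^\top\nabla$. The saddle value $\cV$ satisfies $\nabla\cV=-nb$. So the Jacobian $J$, defined by $Jv=\partial_vb$, is symmetric. By Lemma~\ref{lem:saddle},
\begin{equation}\label{eq:first}
\|J\|\le K,\qquad\|\partial_vC\|_F\le K\sqrt n\,\|v\|.
\end{equation}
Define $\xi_k=(Q-w_ku_ku_k^\top)^{-1}u_k$ and $t_k=u_k^\top\xi_k$. Both are bounded, and
\begin{equation}\label{eq:SM}
Cu_k=\frac{\xi_k}{1+w_kt_k},\qquad g_k=\frac{t_k}{1+w_kt_k}.
\end{equation}
The product $g_kw_k$ increases with $g_k$. So the equation $g_k+t_kg_kw_k=t_k$ determines $g_k$, and hence $\psi_k$ and $w_k$, as smooth functions of $(\eta_k,t_k)$ with bounded derivatives. If $\omega_k=1$ and $g_k\le0.99$, then $t_k$ is the number $t$ of Lemma~\ref{lem:R}.

\subsection{Adding one observation}

Let $Z_j=(x_j,y_j)$. Let $O_j$ be the operation of setting $Z_j=(0,0)$, which removes the $j$th observation from the fit, and let $D_j=1-O_j$.

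When we add an independent observation $(x,y)$ to a sample, a subscript $+$ refers to the enlarged sample. In particular $\psi_+,w_+,t_+$ belong to the new observation. Put
\[
d_+=\frac{w_+}{1+w_+t_+},\qquad\alpha=\frac{\psi_+}{\sqrt n},\qquad Q^\circ=Q_+-w_+uu^\top,\qquad C^\circ=(Q^\circ)^{-1}.
\]
Then $t_+=u^\top C^\circ u$ and $C_+=C^\circ-d_+C^\circ uu^\top C^\circ$. By \eqref{eq:stat}, $(b_+,C_+)$ is the saddle point for the original sample with parameters $a+\alpha u$ and $B=w_+uu^\top$.

\begin{lemma}\label{lem:loo}
We have $b_+-b\prec n^{-1/2}$ and $C^\circ-C\prec n^{-1/2}$. For $j\ne k$ and deterministic bounded $v$,
\[
\eta_j,\ x_j^\top\xi_k,\ x_j^\top Cv\prec1,\qquad D_j\eta_k,\ D_jt_k\prec n^{-1/2}.
\]
\end{lemma}

\begin{proof}
Regard $j$ as the added observation. By \eqref{eq:first}, $\partial_u\eta_k$ and $\partial_ug_k$ are linear forms in $u$ whose coefficient vectors have norm $O(\sqrt n)$ and are independent of $u$. So they are $\Op(1)$, and so is $\partial_uQ$. Take $\tilde b=b+\alpha\partial_ub$ and $\tilde C=(Q+\alpha\partial_uQ+w_+uu^\top)^{-1}$. Since $u_k^\top Cu\prec n^{-1/2}$, the Sherman--Morrison formula gives
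\[
u_k^\top\tilde Cu_k=g_k+\alpha\partial_ug_k+\Op(n^{-1}).
\]
Thus $\tilde\psi_k$ and $\tilde w_k$ are within $\Op(n^{-1})$ of $\psi_k+\alpha\partial_u\psi_k$ and $w_k+\alpha\partial_uw_k$. By \eqref{eq:frame} and \eqref{eq:stab}, $b_+-\tilde b\prec n^{-1}$ and $\|C_+-\tilde C\|_F\prec n^{-1/2}$. This gives all the bounds of order $n^{-1/2}$. The others follow from \eqref{eq:marg}, \eqref{eq:SM} and $C_+x=C^\circ x/(1+w_+t_+)$.
\end{proof}

\section{Repeated leave-one-out differences}

\subsection{Regular variables}

Let $\E_j$ integrate over $Z_j$. For a set of indices, $O_S$, $D_S$ and $\E_S$ denote the corresponding products. All index sets below have bounded size. A \emph{variable} is a scalar or vector function of the observations, and possibly of auxiliary randomness independent of them. It comes with a bounded set of indices, its \emph{marks}, on which it may depend strongly. For example, $\xi_k$ has the mark $k$.

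A variable $A$ is \emph{stable} if $O_UD_TA\prec n^{-|T|/2}$ for all disjoint sets $T,U$ of unmarked indices. A \emph{test for $k$} is a stable scalar whose only mark is $k$. The variable $A$ is \emph{regular} if
\begin{equation}\label{eq:reg}
\E_S\big[z_S\,O_UD_TA\big]\prec n^{-(|S|+|T|)/2},\qquad z_S=\prod_{k\in S}z_k,
\end{equation}
for all such $T,U$, all $S\subset T$, and all tests $z_k$ for $k\in S$ that do not depend on $Z_{T\setminus\{k\}}$. We call $(|S|,|T|)$ the \emph{order} of \eqref{eq:reg}. Taking $S=\emptyset$ shows that regular variables are stable. The operator $O_U$ only changes the sample, and we suppress it in proofs.

In proving \eqref{eq:reg} by induction on $|S|$, we may assume that the tests do not depend on a given $Z_l$ with $l\notin T$. Indeed, write $z_k=O_lz_k+D_lz_k$. In a term containing $D_lz_k\prec n^{-1/2}$, integrate over $S\setminus\{k\}$ first and use the order $(|S|-1,|T|)$. In particular, if $A(v)$ is regular uniformly over deterministic $\|v\|\le1$ and does not depend on $Z_l$, then $A(u_l)$ is regular with the additional mark $l$.

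\begin{lemma}\label{lem:rules}
The following operations preserve regularity.
\begin{enumerate}
\item[\rm(1)] Products, inner products, and smooth functions of boundedly many scalars whose derivatives have polynomial growth. These also preserve stability.
\item[\rm(2)] Passing from a vector $A$ to $x_k^\top A$, where $k$ is unmarked in $A$ and becomes a mark.
\item[\rm(3)] Passing from scalars $f_k$, marked by $k$ and a fixed set, to $n^{-1}\sum_kx_kf_k$, marked by the fixed set.
\item[\rm(4)] Integrating out any collection of observations. Their marks are removed.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $S\subset T$ and put $\varrho=n^{-(|S|+|T|)/2}$. In the \emph{base sample} the observations in $S$ are absent and those in $T\setminus S$ are present. For $P\subset T$ put $A_P=(-1)^{|P\setminus S|}D_PO_{S\setminus P}A$. Switching the observations in $P'\subset T$ on or off changes the base value $A_\emptyset$ to $\sum_{P\subset P'}A_P$.

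(1) M\"obius inversion gives $(AA')_T=\sum_{P\cup P'=T}A_PA'_{P'}$. With Taylor's formula it gives, for every $r_0$,
\begin{equation}\label{eq:cover}
f(A)_T=\sum_{r=1}^{r_0}\frac1{r!}\sum_{P_1\cup\dots\cup P_r=T}f^{(r)}(A_\emptyset)[A_{P_1},\dots,A_{P_r}]+\Op(n^{-r_0/2}),
\end{equation}
where $T$ and the $P_e$ are nonempty. Let $S_e$ consist of the indices of $S$ that lie in $P_e$ and in no other set of the cover. Only the $e$th factor and $z_{S_e}$ depend on $Z_{S_e}$. So we can integrate these observations inside that factor, which becomes $\E_{S_e}[z_{S_e}A_{P_e}]$ and has order $(|S_e|,|P_e|)$. The claim follows from
\begin{equation}\label{eq:count}
\sum_e(|S_e|+|P_e|)\ge|S|+|T|.
\end{equation}

(2) Assume that the tests do not depend on $Z_k$, and write $A=O_kA+D_kA$. Use \eqref{eq:marg} for the first part and $\|x_k\|\le\sqrt n$ for the second. Note that the order $(i,j)$ for $x_k^\top A$ uses only the orders $(i',j)$ and $(i',j+1)$ for $A$, with $i'\le i$.

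(3) The terms with $k\notin T$ contribute $\Op(\varrho)$ by \eqref{eq:frame}. For $k\in T$ we have $D_T(x_kf_k)=x_kD_{T\setminus\{k\}}f_k$. If $k\notin S$, the contribution is $\|x_k\|n^{-1}\Op(\sqrt n\varrho)$. If $k\in S$, it is $n^{-1}\E_k[x_kz_k\Op(n\varrho)]$, and we use $\|\E[fx]\|\le\|f\|_{L^2}$.

(4) The left side of \eqref{eq:reg} vanishes if $T$ contains an integrated index. Otherwise replace the integrated observations by independent copies inside the tests, regard the copies as auxiliary, and apply Jensen's inequality.
\end{proof}

\subsection{The fit is regular}

We need one more perturbation. Given numbers $e_k$ that vanish when $x_k=0$, replace $\tilde R(\eta_k,g_k)$ by $\tilde R(\eta_k,g_k+\sigma e_k)$ in $\cL$. The stationary point and its value are smooth near $\sigma=0$. Let $\partial_\sigma$ denote the derivative at zero with $e$ held fixed. Then $\partial_\sigma\cV=-\frac12\sum e_kw_k$. If $e_k=(x_k^\top\xi_l)^2$ for $k\ne l$ and $e_l=0$, equality of the mixed derivatives of $\cV$ gives
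\begin{equation}\label{eq:adjoint}
\nabla t_l=-\frac1n\sum_ke_k\nabla w_k=-2\,\partial_\sigma b .
\end{equation}
For deterministic bounded $v$ we include $Cv$ and $v^\top Cv$ among the $\xi_l$ and $t_l$. They correspond to a fictitious observation of weight zero with $u_l=v$, which needs no mark.

\begin{proposition}\label{prop:regular}
The vectors $b$ and $\xi_l$, and their derivatives of any fixed order in deterministic bounded directions, are regular. So are their derivatives $\partial_\sigma$ for the choice of $e$ in \eqref{eq:adjoint}. In particular $\nabla t_l$ is regular with mark $l$.
\end{proposition}

\begin{proof}
The vectors $b$ and $\xi_l$ solve
\begin{equation}\label{eq:vec}
\frac1n\sum_kx_k\psi_k=-a,\qquad\frac1n\sum_{k\ne l}x_kw_k\,x_k^\top\xi_l=u_l .
\end{equation}
Each left side has the form $n^{-1}\sum x_kf_k$, where $f_k$ is a smooth function of the \emph{entries} $x_k^\top b$, $u_k^\top\xi_k$ and $x_k^\top\xi_l$, and is affine in the last one.

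\emph{The linearized system.} Let $(\dot b,\dot\xi_l)$ solve the linearization of \eqref{eq:vec} with right sides $r_0,r_l$. Put $\dot C=-C(\sum\dot w_ku_ku_k^\top)C$. Multiplying the $l$th equation by $\xi_l^\top$ gives $\dot t_l=\xi_l^\top r_l-\sum_{k\ne l}\dot w_k(u_k^\top\xi_l)^2$. By \eqref{eq:SM}, $\dot g_l=u_l^\top\dot Cu_l+O(\|r_l\|)$. The linearized form of \eqref{eq:stab} and \eqref{eq:frame} yield
\begin{equation}\label{eq:linstab}
\|\dot b\|+|\dot w|_n\le\Lambda\big(\|r_0\|+|(\|r_l\|)_l|_n\big),\qquad\|\dot\xi_l\|\le\Lambda(\|r_l\|+|\dot w|_n),
\end{equation}
where the second bound uses $x_k^\top\xi_l\prec1$. Suppose that for boundedly many $l$ we drop the equation and impose $\dot\xi_l=0$. The dropped equations then hold with $\|r_l\|\le\Lambda|\dot w|_n$. They add $\Lambda n^{-1/2}|\dot w|_n$ to the first bound, which can be absorbed w.o.p. So \eqref{eq:linstab} remains valid.

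\emph{The induction.} We prove \eqref{eq:reg} for $b$ and all $\xi_l$ by lexicographic induction on the order $(i,j)$. The order $(0,0)$ is Lemma~\ref{lem:saddle}. Let $j\ge1$ and $\varrho=n^{-(i+j)/2}$. By the induction hypothesis and the proof of rule (2), every entry obeys \eqref{eq:reg} at the orders $(i',j')$ with $i'<i$, and at the orders $(i,j')$ with $j'\le j-2$. By \eqref{eq:frame}, it obeys it at the order $(i,j-1)$ in the norm $|\cdot|_n$ over $k\notin T$.

Apply $A\mapsto\E_S[z_SA_T]$ to \eqref{eq:vec}, for $l\notin T$. The right sides vanish. We claim that $\dot b=\E_S[z_Sb_T]$ and $\dot\xi_l=\E_S[z_S(\xi_l)_T]$ solve the linearized system at the base sample, with $\dot\xi_l=0$ for $l\in T\setminus S$ and with right sides $\Op(\varrho)$. By \eqref{eq:linstab} this completes the induction. There are three kinds of summands.

For $k\in S$, the variable $f_k$ obeys \eqref{eq:reg} at the order $(i-1,j-1)$. The summand is $\Op(\varrho)$ as in rule (3).

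For $k\notin T$, use \eqref{eq:cover}. Its remainder bound holds by Lemma~\ref{lem:loo}, since $f_k$ is affine in $x_k^\top\xi_l$. The term $r=1$ is the linearization. We show that each term with $r\ge2$ is $\Op(\varrho)$ in the norm $|\cdot|_n$, by bounding one factor in that norm and the others entrywise.
\begin{itemize}
\item Let $i\ge1$. At most one factor has $S_e=S$, and all others are controlled entrywise. If its set is $P_e=T$, then some index $m\in T\setminus S$ lies in another set. Using $D_m=1-O_m$ we replace $P_e$ by $T\setminus\{m\}$, and the sets still cover $T$. This factor now has order at most $(i,j-1)$, and \eqref{eq:count} applies.
\item Let $i=0$. If all $|P_e|\le j-2$, all factors are controlled entrywise. Otherwise some factor has $|P_e|\ge j-1$, and its norm $|\cdot|_n$ is $\Op(n^{-(j-1)/2})$. The other factors are sums of first differences. For $j\ge3$ they are $\Op(n^{-1/2})$ by induction. For $j\le2$ any factor can be taken as the special one. We take the one coming from $x_k^\top\xi_l$ if it occurs, and use Lemma~\ref{lem:loo} for the others.
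\end{itemize}

For $k\in T\setminus S$, put $T'=T\setminus\{k\}$, so that $(x_kf_k)_T=-x_k(f_k)_{T'}$. Since $\|x_k\|/n\le n^{-1/2}$, we may discard terms $\Op(\sqrt n\varrho)$ from $\E_S[z_S(f_k)_{T'}]$. If $T'=\emptyset$, this discards everything. Otherwise use \eqref{eq:cover} for $T'$. The terms with $r\ge2$ are discarded by the two arguments above, with the entrywise bound at the order $(i,j-2)$ in place of the bound in $|\cdot|_n$. The linear term in $u_k^\top(\xi_k)_{T'}$ is discarded by induction. For $A=b$ or $\xi_l$, write
\[
-x_k^\top A_{T'}=x_k^\top A_T-x_k^\top O_kA_{T'}.
\]
The last term is discarded by \eqref{eq:marg} and induction, because the tests do not depend on $Z_k$. What remains is the $k$th term of the linearization with $\dot\xi_k=0$. This proves the claim.

\emph{Derivatives.} The coefficients of the linearized system are now known to be regular. If its right sides are regular, so is its solution, by the same induction starting from \eqref{eq:linstab}. Each product then contains exactly one unknown factor, which we take as the special one. Each derivative in the statement solves such a system, with right sides built from lower derivatives and the $e_k$ by rules (1)--(3).
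\end{proof}

\subsection{Second-order expansion}

\begin{lemma}\label{lem:second}
Put $t=u^\top Cu$ and $\tau=u^\top Ju$. Then
\begin{equation}\label{eq:second}
b_+=b+\frac{\psi_+}{\sqrt n}Ju+\frac{\psi_+^2\nabla\tau+d_+\nabla t}{2n}+\Op(n^{-3/2}),\qquad
C^\circ=C+\frac{\psi_+}{\sqrt n}\partial_uC+\Op(n^{-1}).
\end{equation}
For deterministic bounded $v,v'$, the variable $nD_j(v^\top b)$ is regular with mark $j$, and
\begin{equation}\label{eq:conc}
v^\top(b-\E b)\prec n^{-1/2},\qquad v^\top(C-\E C)v'\prec n^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $e_k=(x_k^\top Cu)^2$ and $\sigma=-d_+/n$, and put $\mathsf TA=A+\alpha\partial_uA+\frac12\alpha^2\partial_u^2A+\sigma\partial_\sigma A$. By Proposition~\ref{prop:regular}, these derivatives of $\eta_k$, $w_k$ and $Q$ are $\Op(1)$, and so is $x_k^\top\partial_uC\,u$. Hence $x_k^\top(\mathsf TQ)^{-1}u=x_k^\top Cu+\Op(n^{-1/2})$. For $\tilde b=\mathsf Tb$ and $\tilde C=(\mathsf TQ+w_+uu^\top)^{-1}$, the Sherman--Morrison formula gives
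\[
u_k^\top\tilde Cu_k=u_k^\top(\mathsf TQ)^{-1}u_k+\sigma e_k+\Op(n^{-3/2}).
\]
By Taylor's formula, $\tilde\psi_k$ and $\tilde w_k$ are within $\Op(n^{-3/2})$ of $\mathsf T\psi_k$ and $\mathsf Tw_k$. Moreover $a+\alpha u+n^{-1}\sum(\mathsf T\psi_k)x_k=0$ and $\mathsf TQ=\sum(\mathsf Tw_k)u_ku_k^\top$. So \eqref{eq:stab} gives $b_+-\mathsf Tb\prec n^{-3/2}$ and $Q^\circ-\mathsf TQ\prec n^{-1}$. Since $\partial_u^2b=\nabla\tau$ and $\partial_\sigma b=-\nabla t/2$, this is \eqref{eq:second}.

By the envelope theorem and equality of mixed derivatives,
\[
nD_j(v^\top b)=-\int_0^{\omega_j}\partial_v\big[\tilde R(\eta_j,g_j)-y_j\eta_j\big]\,d\omega,
\]
where the integrand is computed with weight $\omega$ on the $j$th observation. It is regular uniformly in $\omega$. Next, \eqref{eq:second} and \eqref{eq:marg} give
\[
v^\top(C_+-C)v=\alpha\,u^\top\nabla(v^\top Cv)-d_+(u^\top C^\circ v)^2+\Op(n^{-1})\prec n^{-1}.
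\]
Thus the Doob martingales of $v^\top b$ and $v^\top Cv$ have increments $\Op(n^{-1})$. Burkholder's inequality and polarization give \eqref{eq:conc}.
\end{proof}

\section{An Edgeworth expansion}

Let $H_e=\sqrt n\,v_e^\top(b-\E b)$ for boundedly many deterministic bounded vectors $v_e$. Put $\kappa_{ee'}=\E H_eH_{e'}$ and $\kappa_{ee'e''}=\E H_eH_{e'}H_{e''}$. Let $f$ be a smooth function whose derivatives have polynomial growth, and write $f_e,f_{ee'}$ for its partial derivatives.

\begin{lemma}\label{lem:edge}
Let $F$ be a regular unmarked scalar function of the sample. Then:
\begin{enumerate}
\item[\rm(i)] $\Var F\prec n^{-1/2}$.
\item[\rm(ii)] $\Cov(F,H_e)\prec n^{-1/2}$, and $\Cov(F,f(H))=\sum_e\Cov(F,H_e)\,\E f_e(H)+\Op(n^{-3/4})$.
\item[\rm(iii)] $\kappa_{ee'e''}\prec n^{-1/2}$, and
$\E[H_1f(H)]=\sum_e\kappa_{1e}\E f_e(H)+\frac12\sum_{e,e'}\kappa_{1ee'}\E f_{ee'}(H)+\Op(n^{-3/4})$.
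\item[\rm(iv)] $\E f(H)=\E f(N)+\Op(\max|\kappa_{ee'e''}|+n^{-3/4})$, where $N$ is centered Gaussian with the covariance of $H$.
\item[\rm(v)] If $F$ is instead regular with the mark of an additional observation $(x,y)$, then $\E[H_eF\mid x,y]\prec n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The variable $\sqrt nD_jF$ is a test for $j$. So \eqref{eq:reg} gives $\E(D_jF)^2\prec n^{-3/2}$, and we apply the Efron--Stein inequality.

The other parts rest on two facts about $Y=n\E_j[z\,D_jF]$.

\emph{First, if $z$ is a test for $j$ and $F$ is regular with $j$ unmarked, then $Y$ is stable, with the marks of $F$.} Indeed, $D_TY$ is the sum over $P\cup P'=T$ of $n\E_j[(O_{T\setminus P}D_Pz)(O_{T\setminus P'}D_{P'}D_jF)]$. If $P$ and $P'$ meet, stability gives the bound $n^{-|T|/2}$. If not, the second factor does not depend on $Z_P$. We may then regard $Z_P$ as auxiliary and $n^{|P|/2}O_{P'}D_Pz$ as a test, and \eqref{eq:reg} gives the same bound.

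\emph{Second, if $z$ is regular with mark $j$ and $F$ is regular and unmarked, then $\Var Y\prec n^{-1/2}$.} For $k\ne j$ write $D_kY=Y_k'+Y_k''$, with
\[
Y_k'=n\E_j\big[O_kz\,D_kD_jF+D_kz\,O_kD_jF\big],\qquad Y_k''=n\E_j\big[D_kz\,D_kD_jF\big].
\]
Both $\sqrt nD_kY$ and $\sqrt nY_k''$ are tests for $k$. So $\zeta=\sqrt nY_k'$ is one too, and it does not depend on $Z_j$. By the first fact, $z'=n\E_k[\zeta D_kz]$ is a test for $j$. Hence
\[
\sqrt n\,\E_k(Y_k')^2=n\E_j\E_k\big[\zeta\,O_kz\,D_kD_jF\big]+\E_j\big[z'\,O_kD_jF\big]\prec n^{-1},
\]
and $\sum_k\E(Y_k')^2\prec n^{-1/2}$.

Put $W=D_jF$. Since $D_kz\prec n^{-1/2}$, the same bound for $Y''_k$ follows once we show $\sum_k\E(D_kW)^2\prec n^{-3/2}$. We have $D_kW=(1-\E_k)W+\E_kD_kW$, and the last term is $\Op(n^{-3/2})$ by \eqref{eq:reg}. Let $W=\sum_PW^P$ be the Hoeffding decomposition in the observations other than $Z_j$. By stability, for each integer $r\ge1$,
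\[
\sum_P|P|^r\,\E(W^P)^2\le K_r\sum_{1\le|T|\le r}\E(D_TW)^2\prec n^{-1}.
\]
By H\"older's inequality,
\[
\sum_k\E\big((1-\E_k)W\big)^2=\sum_P|P|\,\E(W^P)^2\prec(n^{-3/2})^{1-1/r}\,n^{-1/r}.
\]
As $r$ is arbitrary, the sum is $\Op(n^{-3/2})$. The Efron--Stein inequality now gives the second fact.

Let $\pi_j=(1-\E_j)\E_{\{j+1,j+2,\dots\}}$. Then $\pi_j=\pi_jD_j$, and
\begin{equation}\label{eq:cov}
\Cov(F,F')=\sum_j\E[\pi_jF\cdot D_jF'].
\end{equation}
Put $z_{ej}=\sqrt nD_jH_e$, which is regular with mark $j$ by Lemma~\ref{lem:second}. By Taylor's formula,
\begin{equation}\label{eq:Df}
D_jf(H)=n^{-1/2}\sum_ef_e(O_jH)z_{ej}+\frac1{2n}\sum_{e,e'}f_{ee'}(O_jH)z_{ej}z_{e'j}+\Op(n^{-3/2}).
\end{equation}

(ii) Insert \eqref{eq:Df} in \eqref{eq:cov}. For any test $z$ for $j$,
\[
\E_j[z\,\pi_jF]=\E_j\big[(z-\E_jz)\,D_j\E_{\{j+1,\dots\}}F\big]\prec n^{-1}.
\]
Also $\pi_jF\prec n^{-1/2}$. So the last two terms of \eqref{eq:Df} contribute $\Op(n^{-1})$. The first contributes $n^{-3/2}\sum_{e,j}\E[Y_{ej}f_e(O_jH)]$, where $Y_{ej}=n\E_j[z_{ej}\pi_jF]\prec1$. By the second fact, this equals $n^{-3/2}\sum_{e,j}\E Y_{ej}\,\E f_e(H)+\Op(n^{-3/4})$. Finally $n^{-3/2}\sum_j\E Y_{ej}=\Cov(F,H_e)$.

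(iii) The variable $\zeta_j=\sqrt n\,\pi_jH_1$ is regular with mark $j$. By \eqref{eq:cov} and \eqref{eq:Df},
\[
\E[H_1f(H)]=\frac1n\sum_{e,j}\E\big[F_{ej}f_e(O_jH)\big]+\frac1{2n^{3/2}}\sum_{e,e',j}\E\big[F_{ee'j}f_{ee'}(O_jH)\big]+\Op(n^{-1}),
\]
where $F_{ej}=\E_j[\zeta_jz_{ej}]$ and $F_{ee'j}=\E_j[\zeta_jz_{ej}z_{e'j}]$ are regular and unmarked. In the sample without $j$, apply (ii) to the first sum and (i) to the second. By \eqref{eq:Df} for $f_e$ and (i) for $\E_jz_{e'j}$,
\[
\E f_e(O_jH)=\E f_e(H)-n^{-1/2}\sum_{e'}\E z_{e'j}\,\E f_{ee'}(H)+\Op(n^{-3/4}).
\]
Altogether $\E[H_1f(H)]=\sum A_e\E f_e(H)+\sum A_{ee'}\E f_{ee'}(H)+\Op(n^{-3/4})$, with numbers $A_e\prec1$ and $A_{ee'}=A_{e'e}\prec n^{-1/2}$ that do not depend on $f$. Taking $f$ linear and then quadratic identifies them up to $\Op(n^{-3/4})$.

(iv) Differentiate $\E f(\sqrt rH+\sqrt{1-r}N)$ in $r$, with $N$ independent of $H$. Use (iii) for $H$ and Gaussian integration by parts for $N$. The covariance terms cancel, and the rest is $r^{-1/2}\Op(\max|\kappa_{ee'e''}|+n^{-3/4})$.

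(v) Use \eqref{eq:cov} given $(x,y)$, with $H_e$ in the first slot. Each $\sqrt n\,\pi_jH_e$ is a test, so each term is $\Op(n^{-3/2})$.
\end{proof}

\section{The bias}\label{app:bias}

Now take $n$ observations of weight one, $a=0$, and an additional observation $(x,y)$. Put
\[
\bb=\E b,\qquad\bar C=\E C,\qquad\bar J=\E J,\qquad\Gamma=n\Cov(b),\qquad\bar t=u^\top\bar Cu,\qquad r_n=n^{-1/2}(\varsigma_n+n^{-1/4}).
\]
The three matrices are $\Op(1)$. A \emph{regular cubic} is a random cubic form in $u$, depending on the $n$ observations, that is regular and unmarked uniformly over deterministic $\|u\|\le1$. This includes deterministic cubic forms that are $\Op(1)$ on the unit ball. By Lemma~\ref{lem:edge}(i) and the definition of $\varsigma_n$,
\begin{equation}\label{eq:cubic}
n^{-1/2}\|F(x/\sqrt n)\|_{L^2}\prec r_n\qquad\text{for every regular cubic }F.
\end{equation}

\subsection{Gaussian identities and a linear system}

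Define functions of $(h,t,y)$ by
\[
m=\rho'\big(h+t(y-\tfrac12)\big),\qquad\psi=y-m,\qquad d=m(1-m),\qquad s=1-2m.
\]
With subscripts for partial derivatives, $\psi_h=-d$, $d_h=ds$ and $s_h=-2d$. On these functions $\partial_t=(\psi-s/2)\partial_h$. Put $\Psi=\psi_h+\psi^2=s\psi$.

Let $\av{\cdot}$ average over independent $h\sim\mathcal N(\eta,t)$ and $y\sim\mathrm{Bernoulli}(\rho'(\eta))$. By \eqref{eq:key}, given $m$ the first four moments of $\psi$ are $0$, $d$, $ds$ and $d-3d^2$. Put
\[
I_0=\av d,\qquad I_1=\av{ds},\qquad I_2=\av{ds^2},\qquad I_3=\av{d^2}=(I_0-I_2)/4.
\]
Direct differentiation gives
\begin{equation}\label{eq:table}
\begin{aligned}
\av\psi&=0,&\av{\psi_h}&=-I_0,&\av{\psi_{hh}}&=-2\av{\psi_t}=-I_1,\\
\av\Psi&=0,&\av{\Psi_h}&=-I_1,&\av{\Psi_{hh}}&=-2\av{\Psi_t}=4I_3-I_2 .
\end{aligned}
\end{equation}
The derivative of $I_0$ in $t$ is $\av{\frac12d_{hh}+d_t}=-I_3\ge-I_0/4$. So $I_0\ge e^{-t/4}\rho''(\eta)$.

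From now on the $I_r$ are evaluated at $\eta=x^\top\beta$ and $t=\min(\bar t,1)$. Put $C_0=(\E[I_0xx^\top])^{-1}$. Then
\begin{equation}\label{eq:C0}
4I\preceq C_0\preceq e^{1/4}n\,\cI_n^{-1},\qquad u^\top C_0u\le0.755\,e^{1/4}<0.97 .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\mu\in\R^p$ and $E\in\R^{p\times p}$ be deterministic, and put $\delta=x^\top\mu$ and $\theta=u^\top Eu$. Suppose that either
\begin{enumerate}
\item[\rm(a)] $\varpi=-I_1\delta+(2I_3-\frac12I_2)\theta$ and $\|\E[(I_0\delta+\frac12I_1\theta)x]\|\le\varrho$, or
\item[\rm(b)] $\varpi=I_3\theta$ and $\mu=0$.
\end{enumerate}
If $|\E[I_0\,u^\top MEu-\varpi\,u^\top MC_0u]|\le\varrho$ for all $\|M\|\le1$, then $\|\mu\|+\|E\|_*/n\le K\varrho$.
\end{lemma}

\begin{proof}
Put $E_0=C_0\E[\varpi xx^\top]C_0$, $\theta_0=u^\top E_0u$, $N=C_0^{-1/2}E_0C_0^{-1/2}$ and $\mathcal E^2=\|N\|_F^2/n$. The last hypothesis says that $\|(E-E_0)C_0^{-1}\|_*\le n\varrho$. Hence $\|\theta-\theta_0\|_{L^2}\le K\varrho$, and $\|E\|_*/n$, $\|\theta\|_{L^2}$ and $\|\mu\|$ are at most $K(\mathcal E+\varrho)$.

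By \eqref{eq:C0} and the Cauchy--Schwarz inequality, $\theta_0^2\le\|NC_0^{1/2}u\|^2$. By the definition of $C_0$ we get
\[
\E[I_0\theta_0^2]\le\mathcal E^2=\E[\varpi\theta_0].
\]
In case (a),
\[
\varpi\theta=2I_3\theta^2-2\big\langle d\,(\delta+s\theta/2)^2\big\rangle+2\delta\big(I_0\delta+\tfrac12I_1\theta\big).
\]
Since $I_3\le I_0/4$, in both cases $\E[\varpi\theta]\le\frac12\E[I_0\theta^2]+2\|\mu\|\varrho$. Therefore $\mathcal E^2\le\frac12\mathcal E^2+K\varrho(\mathcal E+\varrho)$, and $\mathcal E\le K\varrho$.
\end{proof}

\subsection{Expansion of the new residual}

Put
\[
\Delta=\|\bb-\beta\|+\|\Gamma-\bar C\|_*/n,\qquad\Delta'=\|\bar C-C_0\|_*/n .
\]
Until Section~\ref{sec:cont} we assume
\begin{equation}\label{eq:H}
\Delta+\Delta'\le n^{-1/10}.
\end{equation}
By \eqref{eq:marg}, \eqref{eq:conc} and Lemma~\ref{lem:loo}, $\bar t$ and $t_+$ are within $\Op(n^{-1/10})$ of $u^\top C_0u$. So they are below $0.98$ w.o.p. By exchangeability the same is true of all $t_k$ in the enlarged sample. Removing boundedly many observations, or changing $a$ by at most $n^{-1/4}$, moves $t_k$ by $\Op(n^{-1/4})$. Since $g_k\le t_k$, in each of these fits
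\begin{equation}\label{eq:inactive}
\max_kg_k\le0.985\qquad\text{w.o.p.}
\end{equation}
The modification of $R$ is therefore inactive, and \eqref{eq:local} applies.

Fix a deterministic matrix $M$ with $\|M\|\le1$. Besides $t=u^\top Cu$ and $\tau=u^\top Ju$, put
\[
h=x^\top b,\qquad H'=x^\top M(b-\bb),\qquad H'_+=x^\top M(b_+-\bb),\qquad t'=u^\top MCu,\qquad\tau'=u^\top MJu,
\]
and $\bar t'=u^\top M\bar Cu$.

\begin{lemma}\label{lem:JC}
Assume \eqref{eq:H}.
\begin{enumerate}
\item[\rm(a)] For $\|a\|\le n^{-1/4}$, $\sqrt n(\tau'-t')$ is regular with the mark of the additional observation.
\item[\rm(b)] For $\|a\|\le n^{-1/2}$ and deterministic unit $v$, $\partial_v(\tau'-t')\prec n^{-1/4}$.
\item[\rm(c)] $\|\bar J-\bar C\|_*/n\prec r_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:local}, $\nabla\psi_k=-w_k(Jx_k-\frac12s_k\nabla t_k)$. Differentiating \eqref{eq:stat} gives
\begin{equation}\label{eq:JC}
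J-C=\frac1{2n}\sum_kw_ks_k\,Cx_k(\nabla t_k)^\top .
\end{equation}
So $\sqrt n(\tau'-t')$ is the inner product of $CM^\top u$ with $(2n)^{-1}\sum x_kw_ks_k\,x^\top\nabla t_k$. Part (a) follows from Lemma~\ref{lem:rules} and Proposition~\ref{prop:regular}. For (b), we have $\tau'-t'\prec n^{-1/2}$ and $\partial_v^2(\tau'-t')\prec1$, and we take a difference quotient with step $n^{-1/4}/2$.

For (c), we first show that
\begin{equation}\label{eq:gradt}
\|\nabla t_+-\nabla t\|\le\Lambda\big(|\partial_ut|+n^{-1/2}\big).
\end{equation}
Let $v$ be any unit vector, and let a dot denote $\partial_v$ in the enlarged sample. By \eqref{eq:first} and \eqref{eq:frame}, the arrays $\dot\eta,\dot g,\dot\psi,\dot w$ have norm $|\cdot|_n$ at most $\Lambda$. In particular $|\dot\alpha|\le\Lambda$ and $|\dot w_+|+\|\dot Q^\circ\|_F\le\Lambda\sqrt n$. For $k\le n$,
\[
\dot g_k=-u_k^\top C_+\dot Q^\circ C_+u_k-\dot w_+(u^\top C_+u_k)^2 .
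\]
By Lemma~\ref{lem:loo}, $u^\top C_+u_k$ and $(C_+-C)u_k$ are $\Op(n^{-1/2})$. By \eqref{eq:frame}, $\dot g_k=-u_k^\top C\dot Q^\circ Cu_k$ up to an error of norm $|\cdot|_n$ at most $\Lambda n^{-1/2}$. The derivatives of $\tilde R$ in the two fits differ by $\Op(n^{-1/2})$. So, up to errors of this size, $(\dot b,-C\dot Q^\circ C)$ solves the linearization of \eqref{eq:stat} for the original sample in the direction $v'=v+\dot\alpha u$. Lemma~\ref{lem:saddle} gives $|\dot w-\partial_{v'}w|_n\le\Lambda n^{-1/2}$ over $k\le n$. Hence
\[
\dot t_+=-\frac1n\sum_{k\le n}\dot w_k(x_k^\top C^\circ u)^2=\partial_{v'}t+O(\Lambda n^{-1/2}),
\]
where we used $x_k^\top C^\circ u,\,x_k^\top Cu\prec1$ and $C^\circ-C\prec n^{-1/2}$. This proves \eqref{eq:gradt}.

Now apply \eqref{eq:JC} to the enlarged sample. By exchangeability,
\[
\frac1n\E\tr M(J_+-C_+)=\frac{n+1}{2n^{3/2}}\,\E\big[d_+s_+(\nabla t_+)^\top MC^\circ u\big].
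\]
Both $(\nabla t)^\top MCu$ and $\partial_ut$ are regular cubics. So the right side is $\Op(r_n)$ by \eqref{eq:gradt} and \eqref{eq:cubic}. Finally $\E(J_+-J)$ and $\E(C_+-C)$ are $\Op(n^{-1})$, by \eqref{eq:reg} at the order $(1,1)$ with a constant test. Take the supremum over $M$.
\end{proof}

For the new observation, \eqref{eq:local} reads $\logit m_+=x^\top b_++t_+(m_+-\frac12)$, where $m_+=y-\psi_+$. Insert \eqref{eq:second} and use $\tau-t\prec n^{-1/2}$. With $\psi,d,s$ evaluated at $(h,t,y)$, we obtain
\begin{equation}\label{eq:expand}
\psi_+=\psi+n^{-1/2}\cR+\Op(n^{-1}),\qquad H'_+=H'+\psi t'+n^{-1/2}\cR'+\Op(n^{-1}),
\end{equation}
where
\begin{align*}
\cR&=-d\big\{\psi\sqrt n(\tau-t)+\tfrac12\psi^2\partial_u\tau+\tfrac12(d-s\psi)\partial_ut\big\},\\
\cR'&=\cR t'+\psi\sqrt n(\tau'-t')+\tfrac12u^\top M(\psi^2\nabla\tau+d\nabla t).
\end{align*}
Both are regular with the mark of the additional observation. These formulas hold for all $\|a\|\le n^{-1/4}$.

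\subsection{Closing the equations}

\begin{lemma}\label{lem:boot}
If \eqref{eq:H} holds, then $\Delta\prec r_n$ and $\Delta'\prec n^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:stat} and exchangeability,
\begin{equation}\label{eq:exch}
\E[\psi_+\,x^\top A]=0
\end{equation}
for every vector $A$ that is a symmetric function of the $n+1$ observations. In particular $\E[\psi_+x]=0$ and $\E[\psi_+H'_+]=0$. We evaluate these expectations given $(x,y)$ using \eqref{eq:expand}. The following three steps each make errors of $L^2$ norm $\Op(r_n)$, by \eqref{eq:cubic}.

First we drop $\cR$ and $\cR'$. They are combinations of regular cubics, $\sqrt n(\tau-t)$ and $\sqrt n(\tau'-t')$, with coefficients that are smooth in $(h,H',t,t')$. The cubics are covered by \eqref{eq:cubic}. For a multiple of $\tau'-t'$, replace $t,t'$ in the coefficient by $\bar t,\bar t'$ at a cost $\Op(n^{-1})$, and apply Lemma~\ref{lem:edge}(ii). The mean of $\tau'-t'$ is $\Op(r_n)$ by Lemma~\ref{lem:JC}(c). Its covariances with $h$ and $H'$, multiplied by $\sqrt n$, are deterministic regular cubics. The same applies to $\tau-t$.

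Second, we replace $t,t'$ by $\bar t,\bar t'$ in the main terms. The quadratic Taylor terms are $\Op(n^{-1})$ by \eqref{eq:conc}. The linear ones are again $n^{-1/2}$ times cubics, by Lemma~\ref{lem:edge}(ii).

Third, we replace $(h,H')$ by a Gaussian pair, using Lemma~\ref{lem:edge}(iv). The third cumulants are $n^{-1/2}$ times deterministic regular cubics.

Put $\mu=\bb-\beta$ and $E=\Gamma-\bar C$, and define $\delta,\theta,\varpi$ as in Lemma~\ref{lem:linear}(a). The Gaussian pair has $h\sim\mathcal N(x^\top\beta+\delta,\bar t+\theta)$, $\E H'=0$ and $\Cov(h,H')=\bar t'+u^\top MEu$. Here $\delta$, $\theta$ and $u^\top MEu$ are $\Op(\Delta)$. Integrate by parts in $H'$, expand in $(\delta,\theta)$, and use \eqref{eq:table}. Up to errors of $L^2$ norm $\Op(r_n+\Delta^2)$,
\[
\E[\psi_+\mid x]=-I_0\delta-\tfrac12I_1\theta,\qquad
\E[\psi_+H'_+\mid x]=-I_0\,u^\top MEu+\bar t'\varpi .
\]
Also $\bar t'=u^\top MC_0u+\Op(\Delta')$. Lemma~\ref{lem:linear} gives $\Delta\prec r_n+\Delta(\Delta+\Delta')$, and so $\Delta\prec r_n$ by \eqref{eq:H}.

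Finally, $C_+Q_+=I$ and exchangeability give $\tr M=(n+1)\E[d_+u^\top MC^\circ u]$. By the same approximations the expectation equals $\E[I_0\bar t']+\Op(n^{-1/2})$. Thus $n^{-1}\tr M(\bar CC_0^{-1}-I)\prec n^{-1/2}$ uniformly in $M$, which gives $\Delta'\prec n^{-1/2}$.
\end{proof}

\subsection{Continuity in the sample size}\label{sec:cont}

We now prove \eqref{eq:H}. Keep $p$ and the law of $(x,y)$ fixed, and consider the sample sizes $n\le n'\le n^2$. The assumptions hold uniformly for all of them; for (A3), split the sample into blocks of size $n$. So all preceding estimates hold uniformly with $n'$ in place of $n$. Let $\Theta(n')$ be the corresponding value of $\Delta+\Delta'$.

At $n'=n^2$ we have $p\le\sqrt{n'}$, so both nuclear norms, divided by $n'$, are $\Op(n'^{-1/2})$. Also $g_k\le Kn'^{-1/2}$. The gradient of $\cL/n'$ in $b$ at $(\beta,L)$ is therefore
\[
-\frac1{n'}\sum_kx_k\big(y_k-\rho'(x_k^\top\beta)+O(n'^{-1/2})\big)\prec n'^{-1/4}.
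\]
By strong convexity $b-\beta\prec n'^{-1/4}$. So $\Theta(n')\le n'^{-1/10}$ at $n'=n^2$.

Removing one observation changes $\bb$, $\Gamma$ and $\bar C$ by $\Op(n'^{-1/2})$ in norm, by Lemma~\ref{lem:second} and its proof. The change of normalization only multiplies $\Gamma$ and $\bar C$ by $1+O(1/n')$. Since $I_0$ is Lipschitz in $t$, the same bound holds for $C_0$. So for large $n$ we have $|\Theta(n'-1)-\Theta(n')|\le n'^{-1/3}$. By Lemma~\ref{lem:boot}, $\Theta(n')\le n'^{-1/10}$ implies $\Theta(n')\le n'^{-1/3}$. Downward induction on $n'$ proves \eqref{eq:H}. All the conclusions of this appendix therefore hold, and in particular
\begin{equation}\label{eq:biasfinal}
\|\bb-\beta\|\prec r_n,\qquad\|\Gamma-C_0\|_*+\|\bar C-C_0\|_*+\|\bar J-C_0\|_*\prec\sqrt n .
\end{equation}

\section{The variance of every contrast}

The nuclear norm bounds in \eqref{eq:biasfinal} do not control a given direction. The next result does, and it needs no condition on skewness.

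\begin{proposition}\label{prop:var}
$\|\Gamma-\bar J\|\prec n^{-1/4}$.
\end{proposition}

\begin{proof}
Fix a deterministic unit vector $v$, and let a dot denote $\partial_v$. Thus $\dot h=x^\top Jv$ and $\dot H'=x^\top MJv$ are $\Op(1)$. Put $G=\sqrt n\,v^\top(b-\bb)$ and $G_+=\sqrt n\,v^\top(b_+-\bb)$. By \eqref{eq:second} and Lemma~\ref{lem:JC}(b),
\begin{equation}\label{eq:Gplus}
G_+=G+n^{-1/2}\big\{\psi\dot h+\tfrac12(\psi^2+d)\dot t\big\}+\Op(n^{-3/4}).
\end{equation}
Define the deterministic matrices
\begin{align*}
P_2&=n^{3/2}\,\E[G\,(b-\bb)(b-\bb)^\top],&P_3&=\sqrt n\,\E[GC],\\
P_4&=n\,\E[(b-\bb)(Jv)^\top],&P_5&=\E\dot C .
\end{align*}
They are $\Op(1)$ by Lemma~\ref{lem:edge} and Proposition~\ref{prop:regular}. Put $\cc_r=u^\top P_ru$ and $\cc_r'=u^\top MP_ru$ for $2\le r\le5$, and $\cc_0=x^\top\bar Jv$, $\cc_1=x^\top\Gamma v$, $\cc_1'=x^\top M\Gamma v$. All of these are $\Op(1)$.

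We write $\approx$ for equality up to an error of $L^2$ norm $\Op(n^{-1/4})$. We extend $\av\cdot$ by setting $t=\bar t$ and $t'=\bar t'$, and by letting $H'$ be centered and jointly Gaussian with $h$, with covariance $\bar t'$. Only the rule $\av{H'f}=\bar t'\av{f_h}$, for $f$ free of $H'$, will be used. For smooth $f(h,H',t,t',y)$ affine in $H'$,
\begin{align}
\sqrt n\,\E[Gf\mid x]&\approx\big\langle\cc_1f_h+\cc_1'f_{H'}+\tfrac12\cc_2f_{hh}+\cc_2'f_{hH'}+\cc_3f_t+\cc_3'f_{t'}\big\rangle,\label{eq:ruleG}\\
\E[\dot hf\mid x]&\approx\big\langle\cc_0f+\cc_4f_h+\cc_4'f_{H'}\big\rangle,\qquad\E[\dot tf\mid x]\approx\cc_5\av f.\label{eq:ruleh}
\end{align}
To see \eqref{eq:ruleG}, expand $f$ to first order in $t-\bar t$ and $t'-\bar t'$. Apply Lemma~\ref{lem:edge}(iii) to the leading term and Lemma~\ref{lem:edge}(ii) to the linear terms. The latter give the terms with $\cc_3$ and $\cc_3'$. They also give multiples of expectations such as $\E[Gf_{th}\mid x]$, which are $\Op(n^{-1/2})$ by Lemma~\ref{lem:edge}(iii). To see \eqref{eq:ruleh}, replace $t,t'$ by their means, and apply Lemma~\ref{lem:edge}(ii) to $u^\top Jv$ and Lemma~\ref{lem:edge}(i) to $\dot t$. In all cases the passage to $\av\cdot$ costs $\Op(n^{-1/2})$, by Lemma~\ref{lem:edge}(iv) and \eqref{eq:biasfinal}. The same rules apply to $\dot H'$ and $\dot t'$, with $\Cov(h,\dot H'\mid x)=u^\top MP_4^\top u$.

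\emph{Step 1.} Apply \eqref{eq:exch} with $A$ equal to $\sqrt n\,M$ times the difference of $b_+$ between $a=v/\sqrt n$ and $a=0$. By Lemma~\ref{lem:JC}(b), $\partial_v\cR'\prec n^{1/4}$ between these points. So \eqref{eq:expand} gives
\[
x^\top A=\dot H'+\psi\dot t'+t'(\psi_h\dot h+\psi_t\dot t)+\Op(n^{-1/4}).
\]
We have $\av{\psi^2}=I_0$, $\av{\psi\psi_h}=0$, $\av{(\psi\psi_h)_h}=I_3$ and $\av{\psi\psi_t}=-I_3$. Hence
\[
\E[\psi_+x^\top A\mid x]\approx-I_0\,u^\top M(P_4^\top-P_5)u+\bar t'I_3(\cc_4-\cc_5).
\]
By Lemma~\ref{lem:linear}(b), $\|P_4^\top-P_5\|_*/n\prec n^{-1/4}$. Since $P_5$ is symmetric, $\cc_4\approx\cc_5$ and $\cc_4'\approx\cc_5'$.

\emph{Step 2.} By \eqref{eq:exch}, $\E[\psi_+G_+x]=0$ and $\E[\psi_+H'_+G_+]=0$. Multiply by $\sqrt n$ and insert \eqref{eq:expand} and \eqref{eq:Gplus}. The terms with $\cR$ and $\cR'$ are negligible by Lemma~\ref{lem:edge}(v). We are left with the conditional expectation of
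\[
\sqrt n\,Gf+\dot h\,\psi f+\tfrac12\dot t\,(\psi^2+d)f,
\]
first for $f=\psi$ and then for $f=\psi(H'+\psi t')$.

For $f=\psi$, we use \eqref{eq:table} with $\av{(\psi^2)_h}=0$ and $\av{(\psi^2+d)\psi}=I_1$. This gives
\begin{equation}\label{eq:A}
\sqrt n\,\E[\psi_+G_+\mid x]\approx-I_0(\cc_1-\cc_0)-\tfrac12I_1(\cc_2-\cc_3-\cc_5).
\end{equation}
For $f=\psi(H'+\psi t')$, \eqref{eq:table} and the moments of $\psi$ give
\begin{gather*}
\av{f_h}=-\bar t'I_1,\qquad\av{f_{H'}}=0,\qquad\av{f_{hh}}=-2\av{f_t}=\bar t'(4I_3-I_2),\qquad\av{f_{t'}}=-\av{f_{hH'}}=I_0,\\
\av{\psi f}=\bar t'I_1,\qquad\av{(\psi f)_h}=-\bar t'I_3,\qquad\av{(\psi f)_{H'}}=I_0,\qquad\av{(\psi^2+d)f}=\bar t'(I_2-2I_3).
\end{gather*}
Therefore
\begin{multline}\label{eq:B}
\sqrt n\,\E[\psi_+H'_+G_+\mid x]\approx-I_0(\cc_2'-\cc_3'-\cc_4')\\
+\bar t'\Big[-I_1(\cc_1-\cc_0)+(2I_3-\tfrac12I_2)(\cc_2-\cc_3)-I_3\cc_4+(\tfrac12I_2-I_3)\cc_5\Big].
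\end{multline}
Put $\mu=(\Gamma-\bar J)v$ and $E=P_2-P_3-P_5$, so that $\delta=\cc_1-\cc_0$ and $\theta=\cc_2-\cc_3-\cc_5$. The right side of \eqref{eq:A} is $-I_0\delta-\frac12I_1\theta$. By Step 1, that of \eqref{eq:B} is $\approx-I_0u^\top MEu+\varpi\,u^\top MC_0u$, with $\varpi$ as in Lemma~\ref{lem:linear}(a). That lemma gives $\|(\Gamma-\bar J)v\|\prec n^{-1/4}$, uniformly in $v$.
\end{proof}

\section{Proofs of the main theorems}\label{app:end}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\tilde\ell=\sup_L\cL(\cdot,L)$ with $a=0$. Suppose that at some point the maximizer $L$ has all $g_k<0.99$. It is then a local, hence global, maximizer of the unmodified concave function on the convex set $\{L\succ0:\|Lu_k\|\le1\text{ for all }k\}$. So $\ell_\star=\tilde\ell-\frac p2\log n$ near that point. By \eqref{eq:inactive} this applies w.o.p.\ at the saddle point $b$. Since $\ell_\star$ is convex and $\tilde\ell$ is strictly convex there, $\hb=b$ is the unique minimizer, and \eqref{eq:system} follows from \eqref{eq:local} and \eqref{eq:stat}.

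Differentiating the identity $(\nabla_b\tilde\ell)(b)=na$ in $a$ gives $\hI=nJ^{-1}$. By \eqref{eq:first}, $\hI\succeq c\,\cI_n$.
\end{proof}

We also have $\hI=\cL_{bb}+\cL_{bL}(-\cL_{LL})^{-1}\cL_{Lb}$. Here $\cL_{bb}\prec n$ and $\cL_{bL}\prec\sqrt n$ by \eqref{eq:frame}, and $-\cL_{LL}\succeq cI$. So $J^{-1}\prec1$, and hence $\bar J^{-1}\prec1$.

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Part (a) is \eqref{eq:biasfinal}. For (b), let $V$ have a fixed number $r$ of columns, normalized so that $V^\top\bar JV=I_r$. Then $V\prec1$. By Proposition~\ref{prop:var} and Lemma~\ref{lem:edge}(i), (iii) and (iv),
\begin{equation}\label{eq:final}
V^\top JV\stackrel{\PP}{\longrightarrow}I_r,\qquad\sqrt n\,V^\top(b-\bb)\stackrel{\rm d}{\longrightarrow}\mathcal N(0,I_r).
\end{equation}
For weakly skewed covariates, $\sqrt n\,V^\top(\bb-\beta)\to0$ by (a). The case $r=1$ gives (b).

For (c), $p^{-1}\tr(\cI_nJ/n)$ is an average of regular scalars, so its variance tends to zero. By \eqref{eq:biasfinal} and \eqref{eq:C0}, its mean is at most $e^{1/4}+o(1)$.
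\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lrt}]
The statistic depends only on the column space of $V$, so normalize $V$ as above. Let $b_0$ be $\bb$, or $\beta$ in the weakly skewed case, and put $\Xi=\sqrt n\,V^\top(\hb-b_0)$. Regard $b$ and $\cV$ as functions of $a$, and define the concave function
\[
\mathcal Q(\lambda)=\cV(V\lambda/\sqrt n)-\cV(0)+\sqrt n\,\lambda^\top V^\top b_0,\qquad\lambda\in\R^r .
\]
We have $\nabla\cV=-nb$ and $\nabla^2\cV=-nJ$. The third derivatives of $\cV/n$ in deterministic bounded directions are $\Op(1)$ by Proposition~\ref{prop:regular}. With \eqref{eq:final}, this gives $\mathcal Q(\lambda)+\lambda^\top\Xi\to-\|\lambda\|^2/2$ in probability for each $\lambda$. By concavity the convergence is uniform on compact sets. So with probability tending to one, $\mathcal Q$ has a maximizer $\lambda_*=-\Xi+o_P(1)$, and $2\mathcal Q(\lambda_*)=\|\Xi\|^2+o_P(1)$.

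Put $a_*=V\lambda_*/\sqrt n$. Stationarity gives $V^\top b(a_*)=V^\top b_0$. Hence $b(a_*)$ minimizes $\tilde\ell$ under the constraint, and $\mathcal Q(\lambda_*)=\tilde\ell(b(a_*))-\tilde\ell(\hb)$.

By \eqref{eq:first}, $g_k$ is $K\sqrt n$-Lipschitz in $a$. Apply \eqref{eq:inactive} on an $n^{-1}$-net of the ball of radius $n^{-1/3}$ in the column space of $V$. The net has polynomial size, so w.o.p.\ all $g_k<0.99$ on the whole ball, and in particular at $a_*$. As in the proof of Theorem~\ref{thm:exist}, $b(a_*)$ is then the constrained minimizer of $\ell_\star$, and $\mathrm{LR}(V,b_0)=\mathcal Q(\lambda_*)$. The theorem follows from $\Xi\stackrel{\rm d}{\to}\mathcal N(0,I_r)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:examples}}

We may take $\Sigma=I$. The bound \eqref{eq:PZ} uses only (A1), and it gives $\cI_n\succeq cnI$.

(a) Condition (A2) is immediate for small $\kappa_0$. Since $\E\|x\|^4\le Kp^2$, we also have $p=\E\|x\|^2\le2\kappa_0n$ for large $n$. Let $f$ equal one on $(-\infty,-\frac12]$ and zero on $[-\frac14,\infty)$, and be linear in between. By \eqref{eq:PZ}, $\E f((2y-1)x^\top v)\ge c$ for all unit $v$. By symmetrization, contraction and bounded differences, the empirical means are w.o.p.\ within $K\sqrt{p/n}+c/4$ of these expectations, uniformly in $v$. This gives (A3).

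(b) The matrix $\cI_n/n$ has eigenvalue $\nu$ on the orthogonal complement of $\beta$, and a positive constant eigenvalue along $\beta$. So $x^\top\cI_n^{-1}x\le\kappa/\nu+o(1)$ w.o.p., which gives (A2).

For (A3), as in \cite{CS}, rotate so that $(2y_k-1)x_k=(Y_k,G_k)$. Here $Y_k$ has density $2\rho'(\gamma t)$ with respect to the standard normal law, and $G_k$ is an independent standard Gaussian vector. Write $v=(v_1,v_2)$ accordingly, and put
\[
T=\min_{\|v\|=1}\sum_k\max\big(0,-(2y_k-1)x_k^\top v\big)=\min_{\|v\|=1}\max_{\lambda\in[0,1]^n}-\lambda^\top(v_1Y+Gv_2).
\]
Gordon's comparison theorem, in the form of \cite{TOH} for min--max problems over compact sets, gives $\PP(T<r)\le2\PP(T'\le r)$ for all $r$, where
\[
T'=\min_{\|v\|=1}\max_{\lambda\in[0,1]^n}\big\{-v_1\lambda^\top Y+\|v_2\|\,\lambda^\top N+\|\lambda\|\,v_2^\top N'\big\}
\]
and $N,N'$ are independent standard Gaussian vectors. The choice $\lambda_k=\rho'(-\gamma Y_k)\mathbf 1\{N_k>0\}$ has $\E\lambda_kY_k=0$, $\E\lambda_kN_k=\nu\sqrt{2/\pi}$ and $\E\lambda_k^2=\nu/2$. W.o.p.\ it makes the braces at least
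\[
n\|v_2\|\big(\nu\sqrt{2/\pi}-\sqrt{\nu\kappa/2}\big)-o(n).
\]
The coefficient is positive because $\kappa<4\nu/\pi$. If $\|v_2\|$ is below a small constant, the choice $\lambda_k=\mathbf 1\{v_1Y_k<0\}$ makes the braces at least $cn$. So $T\ge cn$ w.o.p. Since also $\sum_k(x_k^\top v)^2\le9n$ for all unit $v$ w.o.p., the Cauchy--Schwarz inequality gives (A3).

(c) It suffices to show $\|P(a+AW)\|_{L^2}\le Kn\sqrt B$ for cubic forms $P$ bounded on the unit ball. By polarization the associated trilinear form is bounded. We have $\E\|W\|^6\le Kn^3$, so dropping $a$ costs at most $Kn\sqrt B$. Condition on the latent variable and absorb $A$ into $P$. Let $W_j$ be the $j$th block, of size $B_j$, padded with zeros. Since the blocks are independent and centered,
\[
|\E P(W)|=\Big|\sum_j\E P(W_j)\Big|\le K\sum_jB_j^{3/2}\le Kn\sqrt B .
\]
Let $\nabla_jP$ be the gradient in the $j$th block. Then
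\[
P(W)-P(W-W_j)=\nabla_jP(W-W_j)^\top W_j+O(\|W\|\|W_j\|^2),
\]
and $\|\nabla_jP(W-W_j)\|\le\|\nabla_jP(W)\|+K\|W\|\|W_j\|$. The Efron--Stein inequality gives
\[
\Var P(W)\le K\sum_j\big(\E\|\nabla_jP(W)\|^2+nB_j^2\big)\le Kn^2B .
\]
This proves (c).\qed

\end{document}
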